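\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{mathpazo}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{tikz}
\usetikzlibrary{decorations.pathmorphing}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,allcolors=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb{F}_2}
\DeclareMathOperator{\E}{\mathbb{E}}
\renewcommand{\emptyset}{\varnothing}

\title{Two Color Changes Suffice:\\ Antipodal Paths in Edge-Colored Hypercubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Feder and Subi (2013) conjectured that every $2$-edge-coloring of the hypercube $Q_n$ has a path between antipodal vertices that changes color at most once. The special case of antipodal colorings, which is Norin's conjecture, was recently proved by Wu and Yang (2026). For arbitrary colorings, Kirchweger, Peitl, Subercaseaux, and Szeider (2025) found a path with at most $0.3125n+6$ color changes, and Hollom (2026) lowered this to $(\pi/2+o(1))\sqrt n$. We prove that two color changes suffice in every dimension, which is within one of the conjectured value. The proof rests on a Borsuk--Ulam-type lemma for arbitrary labelings of the vertices of $Q_n$. The path we find need not be a geodesic. For geodesics, we improve the leading constant of Hollom's bound from $\pi/2$ to $\sqrt{\pi/2}$.
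\end{abstract}

\section{Introduction}

The known upper bounds on the number of color changes between antipodal vertices of a $2$-edge-colored hypercube come from averaging: one picks the endpoints at random and estimates the cost of joining them. This approach has a built-in limit. If the layers of the cube are colored alternately, then a typical antipodal pair needs on the order of $\sqrt n$ color changes, and only the pairs near the middle layer are cheap. \citet{KPSS} pointed out this barrier, and \citet{Hollom} reached it up to a constant factor. To go below $\sqrt n$, an argument has to locate exceptional vertices.

Parity arguments can do that, and \citet{WY} used one to settle the conjecture of \citet{Norin}. Their proof depends on the assumption that antipodal edges have different colors. In this paper we give a parity argument that assumes nothing about the coloring. We make two contributions.

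\begin{enumerate}
\item We show that every $2$-edge-coloring of $Q_n$ has an antipodal path with at most two color changes. To our knowledge, this is the first bound below order $\sqrt n$. It follows from a lemma about vertex labelings, which we apply to the red components of the coloring.
\item We improve the best known bound for antipodal geodesics from $(\pi/2+o(1))\sqrt n\approx 1.571\sqrt n$ to $(\sqrt{\pi/2}+o(1))\sqrt n\approx1.253\sqrt n$. This part is a refinement of Hollom's argument.
\end{enumerate}

Section~\ref{sec:conjectures} recalls the conjectures and states our results. We prove the labeling lemma in Section~\ref{sec:labeling} and apply it in Section~\ref{sec:two}. Section~\ref{sec:geodesics} treats geodesics, and Section~\ref{sec:conclusion} describes what remains open.

\subsection{Conjectures and Contributions}\label{sec:conjectures}

Let $n\ge2$. We identify the vertices of $Q_n$ with the subsets of $[n]=\{1,\dots,n\}$, two of them being adjacent if they differ in one element, the \emph{direction} of the edge. We abbreviate $x\cup\{i\}$ and $x\setminus\{i\}$ to $x+i$ and $x-i$, and we write $d(x,y)$ for the distance in $Q_n$. The \emph{antipode} of $v$ is $\bar v=[n]\setminus v$, and the edge antipodal to $uv$ is $\bar u\bar v$. A path from a vertex to its antipode is an \emph{antipodal path}. A \emph{geodesic} is a shortest path in $Q_n$, so an antipodal path is a geodesic exactly when it has length $n$.

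Our two colors are red and blue. A \emph{color change} of a path is a pair of consecutive edges of different colors. The \emph{red components} are the connected components of the spanning subgraph formed by the red edges, isolated vertices included, and likewise for blue.

\citet{Norin} conjectured that if antipodal edges always have different colors, then there is a monochromatic antipodal path. This is now a theorem of \citet{WY}. \citet{Djaljapayan} gave a shorter proof, and \citet{Dzavoronok} had earlier handled some classes of colorings by topological means. The following two strengthenings concern all colorings and are open.

\begin{conjecture}[\citealp{FS}]\label{conj:path}
Every $2$-edge-coloring of $Q_n$ has an antipodal path with at most one color change.
\end{conjecture}

\begin{conjecture}[\citealp{LL}]\label{conj:geodesic}
Every $2$-edge-coloring of $Q_n$ has an antipodal geodesic with at most one color change.
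\end{conjecture}

One change cannot be avoided: if the edges in direction $1$ are red and all others are blue, then every antipodal path uses both colors. \citet{KPSS} verified both conjectures for $n=7$ with SAT solvers. For general $n$, Table~\ref{tab:bounds} lists the known upper bounds. Until now, allowing arbitrary paths had not led to a better bound than the one for geodesics.

\begin{table}[ht]
\caption{Upper bounds on the number of color changes in an arbitrary $2$-edge-coloring of $Q_n$.}
\label{tab:bounds}
\centering
\begin{tabular}{@{}lcc@{}}
\toprule
 & Antipodal paths & Antipodal geodesics\\
\midrule
\citet{LL} & $n/2$ & $n/2$\\
\citet{Dvorak} & $(3/8+o(1))\,n$ & $(3/8+o(1))\,n$\\
\citet{KPSS} & $5n/16+6$ & $5n/16+6$\\
\citet{Hollom} & $(\pi/2+o(1))\sqrt n$ & $(\pi/2+o(1))\sqrt n$\\
This paper & $2$ & $(\sqrt{\pi/2}+o(1))\sqrt n$\\
\bottomrule
\end{tabular}
\end{table}

Our main result is the following.

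\begin{theorem}\label{thm:two}
Every $2$-edge-coloring of $Q_n$ has an antipodal path with at most two color changes.

More precisely, there are a vertex $v$, vertices $x\subseteq v$ and $y\subseteq\bar v$, and a path from $v$ to $\bar v$ that consists of a blue geodesic from $v$ to $x$, a red path from $x$ to $y$, and a blue geodesic from $y$ to $\bar v$. Each of the three parts may have length zero.
\end{theorem}

The number of changes needed in the worst case is therefore $1$ or $2$, for every $n$. The precise form of the theorem gives more for two classes of colorings.

\begin{corollary}\label{cor:classes}
Fix a $2$-edge-coloring of $Q_n$.
\begin{enumerate}
\item[(a)] If the antipodal map permutes the blue components, then there is an antipodal path with at most one color change. In particular, Conjecture~\ref{conj:path} holds whenever antipodal edges always have the same color.
\item[(b)] If any two vertices in the same red component are joined by a red geodesic, then there is an antipodal geodesic with at most two color changes.
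\end{enumerate}
\end{corollary}

For geodesics in arbitrary colorings we obtain a more modest improvement.

\begin{theorem}\label{thm:geodesic}
Every $2$-edge-coloring of $Q_n$ has an antipodal geodesic with at most
\[
\sqrt{\pi n/2}+2\ln n+4
\]
color changes. The same bound holds for the average, over all vertices $v$, of the least number of color changes on a geodesic from $v$ to $\bar v$.
\end{theorem}

We do not settle Conjecture~\ref{conj:path} or Conjecture~\ref{conj:geodesic} in general.

\section{A Labeling Lemma}\label{sec:labeling}

This section does not involve edge colors. Let $\lambda\colon V(Q_n)\to\Lambda$ be any map to a finite set of \emph{labels}. Call a path \emph{descending} if each step removes an element, and \emph{rainbow} if its vertices have pairwise different labels. A single vertex counts as a rainbow descending path.

\begin{lemma}[Labeling lemma]\label{lem:labeling}
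For every labeling $\lambda$, there are a vertex $v$ and two rainbow descending paths, one starting at $v$ and one starting at $\bar v$, that have a label in common.
\end{lemma}

We first sketch the argument. A monotone path across a face of the cube gives a simplex, namely the set of its labels, and we discard this simplex if a label repeats. We cut every such path at a vertex $v$, keep the part below $v$, and replace the part above $v$ by its antipodal image. This produces two descending paths, starting at $v$ and $\bar v$, and hence a pair of simplices. Summed modulo $2$, these pairs define a chain map under which the antipodal map swaps the two simplices. If the two simplices were always disjoint, the swap would fix no pair, and a Borsuk--Ulam argument rules this out.

The ingredients are known. Summing over monotone paths is the Freudenthal triangulation, which \citet{WY} use for Norin's conjecture. Cutting a face at each of its vertices is the cubical diagonal of \citet{Serre}. The pairs of disjoint simplices form the deleted product of a simplex \citep[see][]{Matousek}. The final step is the chain-level form of the theorem of \citet{Dold}, as in \citet[Lemma~3.1]{WY}. What differs from \citet{WY} is the chain map. They follow both $\lambda(u)$ and $\lambda(\bar u)$ along a whole path, and they need every edge to preserve one of the two. We follow them on separate parts of the path, and need no such condition.

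\subsection{Faces and label sets}

All vector spaces are over $\F$. For $x\subseteq y\subseteq[n]$, the \emph{face} $[x,y]=\{v: x\subseteq v\subseteq y\}$ has dimension $|y\setminus x|$. Let $C_d$ be the vector space whose basis is the set of $d$-dimensional faces, let $C=\bigoplus_d C_d$, and define linear maps on $C$ by
\[
\partial[x,y]=\sum_{i\in y\setminus x}\bigl([x+i,y]+[x,y-i]\bigr),
\qquad
T[x,y]=[\bar y,\bar x].
\]
Then $T^2=1$ and $T\partial=\partial T$. The pair $(C,\partial)$ is the cellular chain complex of the solid cube, which is contractible. Hence the sum of any two vertices is a boundary, and so is every $c\in C_d$ with $d\ge1$ and $\partial c=0$.

For $d\geq0$, let $S_d$ be the vector space whose basis is the set of $(d+1)$-element subsets of $\Lambda$, and let $S=\bigoplus_d S_d$. Put $\partial\sigma=\sum_{\alpha\in\sigma}(\sigma\setminus\{\alpha\})$ if $|\sigma|\ge2$, and $\partial\sigma=0$ if $|\sigma|=1$. Then $\partial^2=0$. For a sequence of labels, define $\langle\alpha_0,\dots,\alpha_d\rangle\in S_d$ to be the set $\{\alpha_0,\dots,\alpha_d\}$ if the labels are distinct, and $0$ otherwise. For $d\ge1$ we have
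\begin{equation}\label{eq:simplex}
\partial\langle\alpha_0,\dots,\alpha_d\rangle
=\sum_{j=0}^d\langle\alpha_0,\dots,\widehat{\alpha_j},\dots,\alpha_d\rangle,
\end{equation}
where the hat marks a deleted entry. This is the definition of $\partial$ when the labels are distinct. If $\alpha_p=\alpha_q$ with $p\ne q$, then the terms $j=p$ and $j=q$ are equal and all other terms vanish, so both sides are $0$.

For a face $[x,y]$ of dimension $d$, let
\[
\lambda[x,y]=\sum\langle\lambda(x_0),\dots,\lambda(x_d)\rangle\in S_d,
\]
where the sum runs over the $d!$ chains $x=x_0\subsetneq x_1\subsetneq\dots\subsetneq x_d=y$. Every set that occurs in $\lambda[x,y]$ is thus the label set of a rainbow descending path from $y$ to $x$.

\begin{lemma}\label{lem:boundary}
For every face $[x,y]$,
\[
\partial\lambda[x,y]=\sum_{i\in y\setminus x}\bigl(\lambda[x+i,y]+\lambda[x,y-i]\bigr).
\]
\end{lemma}

\begin{proof}
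If $x=y$, both sides are $0$. Otherwise, apply~\eqref{eq:simplex} to each chain. For $0<j<d$, exactly two vertices lie strictly between $x_{j-1}$ and $x_{j+1}$. The terms that delete $x_j$ therefore cancel in pairs. Deleting $x_0$ produces each chain of each face $[x+i,y]$ once, and deleting $x_d$ produces each chain of each face $[x,y-i]$ once.
\end{proof}

\subsection{Cutting faces at a vertex}

The space $S\otimes S$ has as its basis the pairs $\sigma\otimes\tau$ of nonempty label sets. We give $\sigma\otimes\tau$ the degree $|\sigma|+|\tau|-2$, and set
\[
\partial(\sigma\otimes\tau)=\partial\sigma\otimes\tau+\sigma\otimes\partial\tau,
\qquad
T(\sigma\otimes\tau)=\tau\otimes\sigma .
\]
Again $\partial^2=0$, $T^2=1$, and $T\partial=\partial T$. Define a linear map $\Phi\colon C\to S\otimes S$ by
\begin{equation}\label{eq:Phi}
\Phi[x,y]=\sum_{v\in[x,y]}\lambda[x,v]\otimes\lambda[\bar y,\bar v].
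\end{equation}
The second factor makes sense because $v\subseteq y$ implies $\bar y\subseteq\bar v$. The two factors have degrees $|v\setminus x|$ and $|y\setminus v|$, so $\Phi$ preserves degrees.

\begin{lemma}\label{lem:Phi}
We have $\Phi T=T\Phi$ and $\partial\Phi=\Phi\partial$.
\end{lemma}

\begin{proof}
The vertices of $[\bar y,\bar x]$ are the antipodes of the vertices of $[x,y]$. Hence
\[
\Phi[\bar y,\bar x]=\sum_{v\in[x,y]}\lambda[\bar y,\bar v]\otimes\lambda[x,v]=T\Phi[x,y].
\]

For the second identity, apply Lemma~\ref{lem:boundary} to both factors in~\eqref{eq:Phi}. Since $\bar v\setminus\bar y=y\setminus v$, we get $\partial\Phi[x,y]=\Sigma_1+\Sigma_2+\Sigma_3+\Sigma_4$, where
\begin{align*}
\Sigma_1&=\sum_{v}\sum_{i\in v\setminus x}\lambda[x+i,v]\otimes\lambda[\bar y,\bar v],
&
\Sigma_2&=\sum_{v}\sum_{i\in v\setminus x}\lambda[x,v-i]\otimes\lambda[\bar y,\bar v],\\
\Sigma_3&=\sum_{v}\sum_{i\in y\setminus v}\lambda[x,v]\otimes\lambda[\bar y,\bar v-i],
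&
\Sigma_4&=\sum_{v}\sum_{i\in y\setminus v}\lambda[x,v]\otimes\lambda[\bar y+i,\bar v],
\end{align*}
and $v$ ranges over $[x,y]$. The antipode of $v+i$ is $\bar v-i$. So $\Sigma_2$ and $\Sigma_3$ both equal the sum of $\lambda[x,u]\otimes\lambda[\bar y,\bar w]$ over all edges $u\subset w$ of the face $[x,y]$, and they cancel. Exchanging the order of summation in the other two gives
\[
\Sigma_1=\sum_{i\in y\setminus x}\Phi[x+i,y],
\qquad
\Sigma_4=\sum_{i\in y\setminus x}\Phi[x,y-i],
\]
where we used that $\bar y+i$ is the antipode of $y-i$. Their sum is $\Phi\partial[x,y]$.
\end{proof}

\subsection{The parity argument}

Let $D\subseteq S\otimes S$ be spanned by the pairs $\sigma\otimes\tau$ with $\sigma\cap\tau=\emptyset$, and let $D_d$ be its part of degree $d$. The space $D$ is closed under $\partial$ and $T$. Write $N=1+T$, both on $C$ and on $S\otimes S$. Then $N^2=0$, and $N$ commutes with $\partial$ and $\Phi$.

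Disjoint nonempty sets are different, so $T$ matches the basis elements of $D_d$ in pairs. An element of $D_d$ that is killed by $N$ is a sum of such pairs. Choosing one member of each pair shows that
\begin{equation}\label{eq:free}
\text{if $a\in D_d$ and $Na=0$, then $a=Nb$ for some $b\in D_d$.}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:labeling}]
Suppose that the lemma fails for $\lambda$. If $\sigma\otimes\tau$ occurs in the summand of~\eqref{eq:Phi} indexed by $v$, then $\sigma$ and $\tau$ are the label sets of rainbow descending paths starting at $v$ and $\bar v$. They are therefore disjoint, and so $\Phi(C)\subseteq D$.

We first choose $h_d\in C_d$ for $0\le d\le n+1$ such that
\[
h_0=[\emptyset,\emptyset]
\qquad\text{and}\qquad
\partial h_{d+1}=Nh_d\quad(0\le d\le n).
\]
The element $Nh_0$ is a sum of two vertices, so $h_1$ exists. For $d\ge1$ we have $\partial Nh_d=N^2h_{d-1}=0$, so $Nh_d$ is a boundary and $h_{d+1}$ exists. Since $C_{n+1}=0$, we have $h_{n+1}=0$. The elements $a_d=\Phi h_d$ lie in $D_d$, and Lemma~\ref{lem:Phi} gives
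\[
\partial a_{d+1}=Na_d\quad(0\le d\le n),
\qquad a_{n+1}=0.
\]

Next, by downward induction, we find $b_d\in D_d$ such that
\begin{equation}\label{eq:descent}
a_d=\partial b_{d+1}+Nb_d\qquad(0\le d\le n+1).
\end{equation}
For $d=n+1$, take $b_{n+1}=b_{n+2}=0$. If~\eqref{eq:descent} holds for $d+1$, then
\[
N(a_d+\partial b_{d+1})=\partial(a_{d+1}+Nb_{d+1})=\partial^2b_{d+2}=0,
\]
and~\eqref{eq:free} provides $b_d$.

Finally, let $\varepsilon\colon D_0\to\F$ be the sum of the coefficients. The boundary of a basis element of $D_1$ has two terms, and so does the image under $N$ of a basis element of $D_0$. Thus~\eqref{eq:descent} gives $\varepsilon(a_0)=0$. But $a_0=\{\lambda(\emptyset)\}\otimes\{\lambda([n])\}$ is a single basis element, so $\varepsilon(a_0)=1$. This is a contradiction.
\end{proof}

\section{Two Color Changes}\label{sec:two}

We now label each vertex by its red component, as \citet{WY} do for antipodal colorings. With this labeling a rainbow path has no red edge, and a common label supplies a red connection. Figure~\ref{fig:path} shows the resulting path.

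\begin{figure}[ht]
\centering
\begin{tikzpicture}[dot/.style={circle,fill=black,inner sep=1.5pt}]
\fill[red!8,rounded corners=8pt] (0.9,-0.75) rectangle (6.1,0.45);
\draw[very thick,blue] (0,2.4)--(0.5,1.6)--(1,0.8)--(1.5,0);
\draw[very thick,blue] (7,2.4)--(6.25,1.2)--(5.5,0);
\draw[very thick,red,decorate,decoration={snake,amplitude=3pt,segment length=18pt}] (1.5,0)--(5.5,0);
\node[dot,label=left:{$v$}] at (0,2.4) {};
\node[dot] at (0.5,1.6) {};
\node[dot] at (1,0.8) {};
\node[dot,label=below:{$x$}] at (1.5,0) {};
\node[dot,label=right:{$\bar v$}] at (7,2.4) {};
\node[dot] at (6.25,1.2) {};
\node[dot,label=below:{$y$}] at (5.5,0) {};
\node at (1.25,1.5) {$P_1$};
\node at (3.5,0.8) {$P_2$};
\node at (5.75,1.5) {$P_3$};
\node at (3.5,-0.5) {\footnotesize one red component};
\end{tikzpicture}
\caption{The path of Theorem~\ref{thm:two}. Two blue geodesics descend from $v$ and $\bar v$ into the same red component.}
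\label{fig:path}
\end{figure}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $\lambda(u)$ be the red component containing $u$. By Lemma~\ref{lem:labeling}, there are a vertex $v$ and rainbow descending paths $P$ from $v$ and $P'$ from $\bar v$ with a common label. The ends of a red edge have the same label, so all edges of $P$ and $P'$ are blue.

Let $x$ be the first vertex of $P$ whose label occurs on $P'$, and let $y$ be the vertex of $P'$ with $\lambda(y)=\lambda(x)$. Let $P_1$ be the part of $P$ from $v$ to $x$, let $P_2$ be a red path from $x$ to $y$, and let $P_3$ be the part of $P'$ between $y$ and $\bar v$. Since $P$ and $P'$ descend, we have $x\subseteq v$ and $y\subseteq\bar v$, and $P_1$ and $P_3$ are geodesics.

It remains to check that no vertex is repeated. Every vertex of $P_2$ has the label $\lambda(y)$, and no vertex of $P_3$ other than $y$ has this label. The vertices of $P_1$ other than $x$ have labels that do not occur on $P'$, so they lie on neither $P_2$ nor $P_3$. Hence $P_1P_2P_3$ is a path from $v$ to $\bar v$ of the required form.
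\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
Take $v$, $x$, and $y$ from Theorem~\ref{thm:two}.

(a) The vertices $\bar v$ and $y$ lie in one blue component, so by assumption $v$ and $\bar y$ do too. This component also contains $x$. We can therefore walk from $y$ to $x$ along red edges, and then from $x$ to $\bar y$ along blue edges. Erasing closed subwalks leaves a path from $y$ to $\bar y$ whose red edges all precede its blue edges.

(b) Choose the red part to be a geodesic. The sets $x$ and $y$ are disjoint, so $d(x,y)=|x|+|y|$. The whole path then has length
\[
(|v|-|x|)+(|x|+|y|)+(|\bar v|-|y|)=n. \qedhere
\]
\end{proof}

\section{Asymptotic Improvement for Geodesics}\label{sec:geodesics}

The proof of Theorem~\ref{thm:geodesic} follows the averaging argument of \citet{Hollom}, which we reproduce for completeness. That argument bounds the cost of each step by the mean deviation of a hypergeometric variable, which Hollom estimates by the standard deviation. Our only change is to use a normal approximation at this point, which gains a factor $\sqrt{2/\pi}$.

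\begin{lemma}\label{lem:deviation}
If $X$ is a hypergeometric random variable with mean $\mu$ and variance $s^2$, then $\E|X-\mu|\le s\sqrt{2/\pi}+1$.
\end{lemma}

\begin{proof}
We may assume $s>0$. We use two published results. First, a hypergeometric variable is distributed as a sum of independent Bernoulli variables \citep{VM}. Second, let $\xi_1,\dots,\xi_m$ be independent, with mean zero, finite third moments, and total variance $s^2$. Then the $L^1$ distance between the distribution functions of $s^{-1}\sum_j\xi_j$ and of a standard normal variable $Z$ is at most $s^{-3}\sum_j\E|\xi_j|^3$ \citep{Goldstein}.

Take the $\xi_j$ to be the centered Bernoulli summands of $X$. Since $|\xi_j|\le1$, we have $\sum_j\E|\xi_j|^3\le s^2$, and the distance is at most $1/s$. This distance bounds the difference between the expectations of any $1$-Lipschitz function. Hence $\E|X-\mu|/s\le\E|Z|+1/s=\sqrt{2/\pi}+1/s$.
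\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geodesic}]
For distinct vertices $u,w$ and a color $\kappa$, let $g_\kappa(u,w)$ be the least number of color changes on a geodesic from $u$ to $w$, where we count one extra change if the last edge does not have color $\kappa$. The definition gives
\begin{equation}\label{eq:close}
|g_{\mathrm{red}}(u,w)-g_{\mathrm{blue}}(u,w)|\le1.
\end{equation}
Moreover, if $ww'$ is an edge of color $\kappa$ and $d(u,w')=d(u,w)+1$, then appending this edge shows that
\begin{equation}\label{eq:extend}
g_\kappa(u,w')\le g_\kappa(u,w).
\end{equation}

Choose a uniformly random vertex $w_0$, and flip its coordinates in an independent, uniformly random order. This gives an antipodal geodesic $w_0,\dots,w_n$. Let $\kappa_k$ be the color of $w_{k-1}w_k$, and put $A_k=\E\, g_{\kappa_k}(w_0,w_k)$. Then $A_1=0$, and the average in the theorem is at most $A_n$.

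Fix $1\le k\le n-1$. Let $r$ be the number of red edges at $w_k$, and let $X$ be the number of these whose direction is one of the $k$ in which $w_0$ and $w_k$ differ. Given $w_0$ and $w_k$, the color $\kappa_k$ is red with probability $X/k$, and $\kappa_{k+1}$ is red with probability $(r-X)/(n-k)$. Using~\eqref{eq:extend} and then~\eqref{eq:close}, we obtain
\begin{align*}
A_{k+1}-A_k
&\le\E\bigl[g_{\kappa_{k+1}}(w_0,w_k)-g_{\kappa_k}(w_0,w_k)\bigr]\\
&\le\E\left|\frac{r-X}{n-k}-\frac Xk\right|
=\frac{n}{k(n-k)}\,\E\left|X-\frac{kr}{n}\right|.
\end{align*}
Given $w_k$, the directions already used form a uniformly random $k$-subset of $[n]$. So $X$ is then hypergeometric, with mean $kr/n$ and variance
\[
\frac{k(n-k)\,r(n-r)}{n^2(n-1)}\le\frac{k(n-k)}{4(n-1)}.
\]
Lemma~\ref{lem:deviation} now yields
\[
A_{k+1}-A_k\le\frac{n}{\sqrt{2\pi(n-1)}}\cdot\frac1{\sqrt{k(n-k)}}+\frac1k+\frac1{n-k}.
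\]
The function $t\mapsto(t(n-t))^{-1/2}$ is convex on $(0,n)$. Its values at $1,\dots,n-1$ therefore sum to at most its integral over $(0,n)$, which is $\pi$. Summing over $k$ and using $n/\sqrt{n-1}\le\sqrt n+1$, we conclude that
\[
A_n\le\sqrt{\frac\pi2}\,(\sqrt n+1)+2(1+\ln n)\le\sqrt{\frac{\pi n}{2}}+2\ln n+4. \qedhere
\]
\end{proof}

In the alternating coloring of the layers, every path from $v$ to $\bar v$ has at least $\bigl|\,2|v|-n\,\bigr|-1$ color changes \citep[Appendix~A]{KPSS}. The average of this quantity is $(\sqrt{2/\pi}+o(1))\sqrt n$. As a bound on the average, Theorem~\ref{thm:geodesic} is thus within a factor $\pi/2+o(1)$ of optimal.

\section{Conclusion}\label{sec:conclusion}

We have shown that two color changes are always enough for an antipodal path, whereas the best previous bound grew like $\sqrt n$. Two gaps remain.

The first is the step from two changes to one. Conjecture~\ref{conj:path} would follow if one of the two paths in Lemma~\ref{lem:labeling} could always be taken to be a single vertex, but this strengthening is false. In $Q_3$, give the four sets of size at least $2$ one common label, and give every other vertex a label of its own. Then no rainbow descending path from a vertex $v$ contains the label of $\bar v$. Indeed, for $|v|\le2$ no subset of $v$ has that label, and for $|v|=3$ the first step already repeats a label. The example arises from the coloring whose red edges are the three edges at $[3]$, which does satisfy the conjecture. It shows only that a proof needs a further idea.

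The second gap concerns geodesics. In Theorem~\ref{thm:two}, only the red part can make the path longer than $n$, but our argument gives no control over its length. We do not know whether every $2$-edge-coloring of $Q_n$ has an antipodal geodesic with $o(\sqrt n)$ color changes.

\end{document}
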